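\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mg}{\mathsf{g}}
\newcommand{\mh}{\mathsf{h}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title[Smooth actions of simple algebraic $\Q$-groups]{Smooth actions of simple algebraic $\Q$-groups on compact manifolds of any dimension}
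\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $n\ge3$, then every $C^\infty$ action of $\SL(n,\Q)$ on a compact manifold extends to $\SL(n,\R)$. No invariant measure is assumed, and the dimension is arbitrary. More generally, let $\GG$ be a simply connected, almost-simple algebraic $\Q$-group that is not of type~$A_1$. After passing to a subgroup of finite index, every $C^\infty$ action of $\GG(\Q)$ on a compact manifold extends to a finite cover of $\GG(\R)$. The same holds for $S$-arithmetic subgroups when enough primes are inverted. This yields the sharp dimension bounds for volume-preserving actions that were conjectured by Morris and Zimmer.
\end{abstract}

\maketitle

\section{Introduction}

Morris and Zimmer \cite{MZ} showed that a nontrivial, volume-preserving, $C^\infty$ action of $\SL(n,\Q)$ on a compact manifold requires dimension at least~$n$, and they conjectured that it requires dimension at least $n^2-1$. They made a similar conjecture for other simple $\Q$-groups~$\GG$ of higher rank, with the dimension of the smallest simple factor of $\GG(\R)^\circ$ in the role of $n^2-1$. We derive these conjectures (for $n\ge3$) from a superrigidity theorem that needs neither an invariant volume nor a bound on the dimension. Here is the basic case. (Manifolds have no boundary.)

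\begin{thm}\label{SLn}
Let $n\ge3$. Every $C^\infty$ action of\/ $\SL(n,\Q)$ on a compact manifold~$M$ extends to a unique $C^\infty$ action of\/ $\SL(n,\R)$. If the action is nontrivial and preserves a volume, then $\dim M\ge n^2-1$.
\end{thm}

\begin{rem}
The bound is attained by the quotient of $\SL(n,\R)$ by a cocompact lattice. Both conclusions fail for $\SL(n,\Z)$, which acts on the $n$-torus. So they cannot be obtained merely by restricting the action to a lattice in $\SL(n,\R)$.
\end{rem}

For a set $P$ of primes, finite or infinite, let $\Z_P=\Z[1/p : p\in P]$. Theorem~\ref{SLn} comes from the following general result.

\begin{thm}\label{main}
Assume:
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item $\GG$ is a connected, simply connected, almost-simple algebraic group over\/~$\Q$, whose simple factors over\/~$\C$ are not of type~$A_1$,
\item $M$ is a compact manifold of dimension~$d$,
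\item $P$ is a set of primes, and\/ $\GG$ is split over\/~$\Q_p$ for more than $d$ of the primes $p\in P$, and
\item $\Lambda$ is a subgroup of finite index in\/ $\GG(\Z_P)$ that acts on~$M$ by $C^\infty$ diffeomorphisms.
\end{enumerate}
Then there exist a connected, finite cover $L$ of\/ $\GG(\R)$, a subgroup $\Lambda_0$ of finite index in~$\Lambda$, and a lift of $\Lambda_0$ to a dense subgroup of~$L$, such that the action of $\Lambda_0$ extends to a $C^\infty$ action of~$L$ on~$M$.
\end{thm}

By the Chebotarev Density Theorem, $\GG$ is split over $\Q_p$ for infinitely many~$p$. Hence the theorem applies to $\GG(\Q)$ in every dimension.

For a real simple Lie algebra $\mathfrak h$, let $c(\mathfrak h)$ be the least codimension of a proper subalgebra. Put $v(\mathfrak h)=\dim\mathfrak h$ if $\mathfrak h$ is noncompact, and $v(\mathfrak h)=c(\mathfrak h)$ if $\mathfrak h$ is compact. An action is \emph{finite} if it factors through a finite group.

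\begin{cor}\label{dims}
Let\/ $\GG$ be any almost-simple linear algebraic group over\/~$\Q$ whose simple factors over\/~$\C$ are not of type~$A_1$. Suppose a subgroup of finite index in\/ $\GG(\Q)$ has a $C^\infty$ action on a compact manifold~$M$, and let $\mathfrak h$ range over the simple ideals of the Lie algebra of\/ $\GG(\R)$.
\begin{enumerate}
\item\label{dims-vol} If the action preserves a volume, and $\dim M<\min v(\mathfrak h)$, then it is finite.
\item\label{dims-gen} If $\dim M<\min c(\mathfrak h)$, then the action is finite.
\item\label{dims-cpt} If\/ $\GG(\R)$ is compact, then the action preserves a $C^\infty$ Riemannian metric.
\end{enumerate}
\end{cor}

\begin{rems}
\leavevmode
\begin{enumerate}
\item Part (\ref{dims-vol}) contains the main theorem of \cite{MZ} and the general conjecture stated there. It needs no hypothesis on isotropy, on local ranks, or on the Congruence Subgroup Property. The bound is sharp, because the adjoint group of $\mathfrak h$ has a compact homogeneous space of dimension $v(\mathfrak h)$ with an invariant volume. Part (\ref{dims-cpt}) is the $C^\infty$ case of the invariant-metric conjecture of Gonen Cohen \cite[\S1.3]{GC}.

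\item The closest earlier results concern lattices. Brown, Fisher, and Hurtado \cite{BFH,BFH2} proved Zimmer's conjecture for cocompact lattices in $\SL(n,\R)$ and for $\SL(n,\Z)$. Actions of lattices in $\SL(n,\R)$ are classified in dimension $n-1$ \cite{BRHWbdry} and, if real-analytic, in dimension~$n$ \cite{RHW}. Lee and Miller \cite{LM} proved the volume-preserving conjecture for all lattices in groups with higher-rank factors; the bound there is the least dimension of a nontrivial representation. They also showed that volume-preserving actions of higher-rank $p$-adic lattices are isometric in every dimension. Without a volume, Gonen Cohen \cite{GC} proved finiteness for $p$-adic lattices, and for anisotropic $\Q$-groups, in dimensions below the rank.

\item Discontinuous actions of $\SL(n,\Q)$ are the subject of the recent preprint \cite{GC2}, whose text we have not seen. By Theorem~\ref{SLn}, such actions cannot be $C^\infty$ actions on a compact manifold when $n\ge3$.

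\item The outline of our proof is that of \cite{BFH}: invariant measures on the suspension, subexponential growth, and strong property~$(T)$. We apply it only in the $p$-adic directions, since growth in the real direction may be exponential. Two further arguments are needed. Lemma~\ref{HS}, a measurable analogue of the Hilbert--Smith property, removes the restriction on the dimension. Proposition~\ref{growth} uses a random detour at a second prime to deal with the cusps.
\end{enumerate}
\end{rems}

\section{Proof of Theorem~\ref{main}}

We may assume $d\ge1$. Fix a set $S\subseteq P$ of $d+1$ primes at which $\GG$ is split, and let $\Gamma=\Lambda\cap\GG(\Z_S)$. Fix a Riemannian metric $\mg_0$ on~$M$. Identities between measurable objects are understood to hold almost everywhere.

\begin{notation}
\leavevmode
\begin{enumerate}
\item $G_\infty=\GG(\R)$, which is connected, and $G_p=\GG(\Q_p)$. Put $G_S=\prod_{p\in S}G_p$ and $G=G_\infty\times G_S$. Then $\Gamma$ is a lattice in~$G$. We write $dy$ for the invariant probability measure on $Y=G/\Gamma$.
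\item For $p\in S$, we identify $G_p$ with the $\Q_p$-points of a Chevalley group, and let $K_p$ be its group of $\Z_p$-points, where $\Z_p$ denotes the $p$-adic integers. Every simple factor of $G_p$ has rank at least two. Put $K=\prod_{p\in S}K_p$.
\item $Q=Q_\infty\times\prod_{p\in S}Q_p$ is a compact, symmetric neighborhood of~$e$ that generates~$G$, with $K_pQ_pK_p=Q_p$. Put
\[ |g|=\min\{n\ge1 : g\in Q^n\},\qquad \delta(y)=\min\{|g| : g\Gamma=y\}. \]
\item $\omega\colon Y\to G$ is a Borel section with $|\omega(y)|=\delta(y)$ and $\omega(ky)=k\,\omega(y)$ for $k\in K$. (It exists because $K$ acts freely on~$Y$, since $\Gamma$ embeds in~$G_\infty$.) Put
\[ \beta(g,y)=\omega(gy)^{-1}g\,\omega(y)\in\Gamma. \]
This is a cocycle, and $\beta(k,y)=e$ for $k\in K$.
\item $X=Y\times M$, with the action $g(y,m)=(gy,\beta(g,y)m)$. This is the suspension $(G\times M)/\Gamma$. For $x=(y,m)$, we write $D_xg$ for the derivative of $\beta(g,y)$ at~$m$.
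\item $\cP$ is the set of probability measures on~$X$ that project to~$dy$.
\end{enumerate}
\end{notation}

\subsection{Standard facts}

\begin{lem}\label{facts}
Let $q\in S$.
\begin{enumerate}
\item\label{facts-dense} $G_q\Gamma$ is dense in~$G$. Hence $G_q$ is ergodic on~$Y$.
\item\label{facts-LMR} $\Gamma$ is finitely generated, and the word length of $\gamma\in\Gamma$ is $O(|\gamma|)$.
\item\label{facts-T} There is a compactly supported, $K_q$-bi-invariant probability measure $\lambda_q$ on~$G_q$, such that $\|\pi(\lambda_q)-\Pi\|\le1/2$ for every unitary representation~$\pi$ of~$G_q$. Here $\Pi$ is the projection onto the invariant vectors. Consequently,
\begin{equation}\label{gap}
\|\xi-\Pi\xi\|\le2\int\|\pi(g)\xi-\xi\|\,d\lambda_q(g)\quad\text{for every vector }\xi.
\end{equation}
\item\label{facts-tail} The measure of $\{\delta>n\}$ decays exponentially in~$n$.
\end{enumerate}
Parts {\upshape(\ref{facts-dense})} and {\upshape(\ref{facts-LMR})} also hold for arithmetic groups defined by any nonempty subset of~$S$.
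\end{lem}

\begin{proof}
(\ref{facts-dense}) This is Strong Approximation \cite[Thm.~7.12]{PR}, together with the fact that $G$ has no proper closed subgroup of finite index.

(\ref{facts-LMR}) See \cite{LMR}. The total rank of $G$ is at least two.

(\ref{facts-T}) This expresses property~$(T)$ for~$G_q$; see \cite[Prop.~2.3]{dlS}. Averaging over $K_q$ on both sides preserves the estimate.

(\ref{facts-tail}) This argument is well known (cf.\ \cite{dlS}). Suppose $\lambda_q$ is supported in~$Q^r$. No element of the support of $\lambda_q^{*n}$ moves a point of $\{\delta=1\}$ into $\{\delta>1+rn\}$. By (\ref{facts-dense}) and (\ref{facts-T}), the product of the measures of these two sets is at most $2^{-n}$.
\end{proof}

A \emph{$\Gamma$-bundle} is a real vector bundle $E$ over~$M$, with a continuous inner product, on which $\Gamma$ acts by continuous bundle automorphisms that cover the action on~$M$. The inner product need not be invariant. Put
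\[ \ell_E(\gamma)=\max_{\xi\in E,\ \|\xi\|=1}\bigl|\log\|\gamma\xi\|\bigr|. \]
This function is symmetric and subadditive. Since $|\beta(g,y)|\le2|g|+2\delta(y)$, Lemma~\ref{facts}(\ref{facts-LMR}) gives
\begin{equation}\label{integrable}
\ell_E(\beta(g,y))\le C\bigl(|g|+\delta(y)\bigr).
\end{equation}
The right side has finite moments of all orders, by Lemma~\ref{facts}(\ref{facts-tail}). So the following form of Zimmer's Cocycle Superrigidity Theorem applies to $\Gamma$-bundles.

\begin{thm}[{\cite[Thm.~1.4]{FM}}]\label{CSR}
Let $q\in S$. Let $c$ be a $\GL(N,\R)$-valued Borel cocycle over an ergodic, probability-preserving action of~$G_q$, such that $\sup_{g\in Q_q}\log^+\|c(g,\cdot)\|$ is integrable. Then $c$ is cohomologous to a cocycle with values in $\Orth(N)$.
\end{thm}

The cited statement also allows a factor that is a continuous homomorphism $G_q\to\GL(N,\R)$. Such a homomorphism has open kernel, and is therefore trivial.

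\subsection{Invariant measures}

We call $a\in G_p$ \emph{regular} if it is the value at~$p$ of a regular cocharacter of the standard split torus. In that case, put
\[ U(a)=\{u\in G_p : a^{-n}ua^n\to e\text{ as }n\to+\infty\},\qquad H_n(a)=a^{-n}\bigl(U(a)\cap K_p\bigr)a^n. \]
The compact groups $H_n(a)$, for $n\in\Z$, decrease to $\{e\}$, and their union is $U(a)$. The groups $U(a)$ and $U(a^{-1})$ generate~$G_p$. By the Mautner phenomenon, $a$ is ergodic on~$Y$.

Choose any regular $a_p\in G_p$ for each $p\in S$. These elements generate a group $A\cong\Z^{d+1}$. Our first goal is:

\begin{prop}\label{rigidity}
Every $A$-invariant measure in~$\cP$ is $G_S$-invariant.
\end{prop}

We first obtain invariance at one prime. This is a version of the invariance principle of Ledrappier \cite{Led} and Avila--Viana \cite{AV}, used as in \cite{BDZ,GC} (see also \cite{BRHW}). We give a direct proof for our setting.

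\begin{lem}\label{oneprime}
If $\mu\in\cP$ is $A$-invariant and ergodic, then $\mu$ is $G_q$-invariant for some $q\in S$.
\end{lem}

\begin{proof}
Fix $q\in S$, let $a$ be $a_q$ or $a_q^{-1}$, and write $H_n=H_n(a)$. Suppose $\mu$ is not $U(a)$-invariant. We claim there is some $I>0$, such that
\begin{equation}\label{entropy}
nI\le d\int\log^+\|D_xb\|\,d\mu(x)
\end{equation}
whenever $b\in A$ has $G_q$-component $a^n$, with $n\ge1$.

The average of $\mu$ over $H_n$ is the translate by $a^{-n}$ of its average over~$H_0$, and it converges weakly to~$\mu$ as $n\to+\infty$. If the averages over $H_0$ and $H_1$ were equal, then all of these averages would equal~$\mu$, contrary to our assumption. So there is a bounded Borel function $f$ on~$X$, continuous in the variable~$m$, that is $H_1$-invariant, has average $0$ on every $H_0$-orbit, and satisfies $\int f\,d\mu>0$. For small $\epsilon>0$, the function $\phi=\log(1+\epsilon f)$ has $I:=\int\phi\,d\mu>0$. Put
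\[ \phi_b=\sum_{i=0}^{n-1}\phi\circ a^i,\qquad \psi_N=\sum_{j=0}^{N-1}\phi_b\circ b^j. \]
The function $\exp(\phi\circ a^ib^j)$ is $H_{nj+i+1}$-invariant, and has average~$1$ on every $H_{nj+i}$-orbit. Averaging successively over $H_{nN-1},\dots,H_0$, we see that $e^{\psi_N}$ has average~$1$ on every $H_0$-orbit. Since $H_0\subset K$ preserves $dy$ and fixes the $M$-coordinate, this means
\begin{equation}\label{martingale}
\int_Y e^{\psi_N(y,m)}\,dy=1\quad\text{for every }m\in M.
\end{equation}

For $x=(y,m)$ and small $r>0$, let $o_r(x)$ and $\kappa_r(x)$ be the suprema of
\[ |\phi_b(y,m')-\phi_b(y,m)|\qquad\text{and}\qquad\log^+\|D_{(y,m')}b\|, \]
respectively, over all $m'$ with $\dist(m,m')\le r$. Suppose \eqref{entropy} fails. By dominated convergence, we may fix $r$ with $\int(\phi_b-o_r)\,d\mu>d\int\kappa_r\,d\mu$. By the Birkhoff Ergodic Theorem, there are then constants $s>dt>0$, such that the sets
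\[ X_N=\Bigl\{x : \sum_{j<N}(\phi_b-o_r)(b^jx)\ge sN\ \text{ and }\ \sum_{j<N}\kappa_r(b^jx)\le tN\Bigr\} \]
satisfy $\liminf\mu(X_N)>0$.

Choose an $re^{-tN}$-dense subset of~$M$ with $O(e^{dtN})$ points. Given $(y,m)\in X_N$, let $m'$ be a point of this subset within $re^{-tN}$ of~$m$. By induction on~$j$ and the Mean Value Theorem, $\beta(b^j,y)m$ and $\beta(b^j,y)m'$ are within distance $r$ for all $j\le N$. Hence $\psi_N(y,m')\ge sN$. For each~$m'$, the set of $y$ with this property has measure at most $e^{-sN}$, by \eqref{martingale}. So $\mu(X_N)=O(e^{(dt-s)N})\to0$. This contradiction proves the claim.

The Multiplicative Ergodic Theorem for $\Z^k$-actions \cite[\S2]{BRHWergodic} provides homomorphisms $\chi_1,\dots,\chi_d\colon A\to\R$, such that
\[ \lim_{k\to\infty}\frac1k\int\log^+\|D_xb^k\|\,d\mu=\max\{0,\chi_1(b),\dots,\chi_d(b)\}. \]
Write $b=\prod_q a_q^{n_q}$, and apply \eqref{entropy} to large powers of $b$ or of $b^{-1}$. We conclude that if $\mu$ is not $G_q$-invariant, then $|n_q|\le C\max_i|\chi_i(b)|$ for all $b\in A$. If this were true for every $q\in S$, then $(\chi_1,\dots,\chi_d)$ would extend to an injective linear map $\R^{d+1}\to\R^d$.
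\end{proof}

The next lemma passes from one prime to the others. Step~1 adapts Zimmer's proof of discrete spectrum \cite{Zspec} to singular measures and to bundles, using the theory of compact extensions \cite{Fur,Zext}. Step~2 is a measurable substitute for the theorem that groups of diffeomorphisms have no small compact subgroups \cite{BM}. For a Kazhdan group that acts on $M$ itself, \cite[Thm.~1.4]{LM} draws a stronger conclusion from a measurable invariant metric. Here $G_q$ acts only on the bundle~$X$, and we do not use that result.

\begin{lem}\label{HS}
Let $p,q\in S$ be distinct. If $\eta\in\cP$ is $G_q$-invariant and ergodic, then $\eta$ is invariant under an open subgroup of~$K_p$.
\end{lem}

\begin{proof}
We have $\beta(g,ky)=\beta(g,y)$ for $g\in G_q$ and $k\in K_p$. So $G_q$ acts on $Y_0=K_p\backslash Y$ and on $X_0=Y_0\times M$. The image $\sigma$ of $\eta$ in~$X_0$ is ergodic. Let $\sigma_y$ be its fiber measures. In Steps 1 and~2, the points $x=(y,m)$, $x'=(y,m')$, and $x''=(y,m'')$ always lie in a single fiber of~$X_0$.

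Embed $M$ in a Euclidean space~$V$. By Theorem~\ref{CSR}, there is a measurable family of isomorphisms $R_x\colon T_mM\to\R^d$, such that
\[ c(g,x):=R_{gx}\circ D_xg\circ R_x^{-1}\in\Orth(d)\quad\text{for }g\in G_q. \]
Extend $R_x$ to~$V$ by orthogonal projection onto $T_mM$, and put
\[ \rho(x,x')=|R_x(m'-m)|+|m'-m|^2,\qquad u(x,x')=\frac{R_x(m'-m)}{\rho(x,x')}, \]
with $u(x,x)=0$. Then $|u|\le1$. For each $g\in G_q$ and almost every~$x$, differentiability shows that, as $m'\to m$, the quantity $\rho(x,x')$ is comparable to $|m'-m|$, and
\begin{equation}\label{firstorder}
\frac{\rho(gx,gx')}{\rho(x,x')}\to1,\qquad u(gx,gx')-c(g,x)\,u(x,x')\to0.
\end{equation}
Say that a measurable map $f\colon X_0\to\R^N$ has \emph{finite rank} if $f(gx)=c_f(g,y)f(x)$ for some cocycle $c_f\colon G_q\times Y_0\to\Orth(N)$.

\smallskip
\emph{Step 1. The coordinate $y$ and countably many finite-rank maps generate the $\sigma$-algebra of $(X_0,\sigma)$.}
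For $r>0$, define
\[ k_r(x,x')=\frac1{n_r(x)}\Bigl(1+\frac{\rho(x,x')}r\Bigr)^{-d-1}, \]
where $n_r(x)$ is chosen so that $\int k_r(x,x')\,d\sigma_y(m')=1$. By the Besicovitch Differentiation Theorem, $\liminf_{r\to0}r^{-d}\sigma_y(B(m,r))>0$ for almost every~$x$. Hence $\liminf r^{-d}n_r(x)>0$. Outside any fixed neighborhood of~$m$, the function $n_r(x)k_r(x,\cdot)$ is $O(r^{d+1})$. So the probability measures $k_r(x,\cdot)\,\sigma_y$ concentrate at~$m$ as $r\to0$.

By \eqref{firstorder}, the ratio of $n_r(gx)k_r(gx,gx')$ to $n_r(x)k_r(x,x')$ tends to~$1$ as $m'\to m$, uniformly in~$r$. Applying the concentration at both $x$ and~$gx$, we obtain
\[ \int|k_r(gx,gx')-k_r(x,x')|\,d\sigma_y(m')\to0\quad\text{as }r\to0. \]
Thus the unit vectors $\sqrt{k_r}\in L^2(\sigma\times_{Y_0}\sigma)$ are asymptotically invariant under each $g\in G_q$. By \eqref{gap}, the invariant functions $(\Pi\sqrt{k_r})^2$ approximate $k_r$ in~$L^1$. After truncation, we have bounded, invariant kernels $k'_r$ with $\|k'_r-k_r\|_1\to0$. Therefore, for every $\phi\in C(M)$,
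\begin{equation}\label{approxid}
\int k'_r(x,x')\,\phi(m')\,d\sigma_y(m')\to\phi(m)\quad\text{in }L^1(\sigma).
\end{equation}

Each $k'_r$ defines an equivariant, measurable field of Hilbert--Schmidt operators $T_y$ on the spaces $L^2(\sigma_y)$. By ergodicity, the nonzero eigenvalues of $T_yT_y^*$, and their finite multiplicities, do not depend on~$y$. A measurable choice of orthonormal basis in one eigenspace is a finite-rank map. These eigenspaces span the closure of the range of~$T_y$. So the left side of \eqref{approxid} is measurable with respect to $y$ and these maps. Letting $r=1/j\to0$ completes Step~1.

\smallskip
\emph{Step 2. Finitely many of these maps suffice.}
Let $\cB_j$ be the $\sigma$-algebra generated by $y$ and the first $j$ maps. It is $G_q$-invariant. Let $\sigma^j_x$ be the conditional measures of $\sigma$ over~$\cB_j$. Choose $x,x',x''$ at random, each with law~$\sigma$, from the relatively independent joining over~$\cB_j$. By martingale convergence, $F(x)-F(x')\to0$ in probability as $j\to\infty$, for every measurable function~$F$. In particular, $m'-m\to0$ and $R_{x'}-R_x\to0$ in probability. Put
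\[ v_j(x)=\int u(x,x')\,d\sigma^j_x(x'). \]

We claim that $v_j\to0$ in $L^2$. By \eqref{firstorder}, the $v_j$ are asymptotically invariant in the unitary representation of $G_q$ on $L^2(X_0;\R^d)$ defined by~$c$. So $v_j-\Pi v_j\to0$, by \eqref{gap}. The pointwise inner product of two invariant vectors is an invariant function, and hence is constant. So the space of invariant vectors has dimension at most~$d$, and $\{v_j\}$ is precompact. Let $v$ be a limit point. Along the corresponding subsequence, $\E[v_j\mid\cB_j]\to v$. On the other hand,
\[ \E[v_j\mid\cB_j]=\tfrac12\,\E\bigl[u(x,x')+u(x',x)\mid\cB_j\bigr]\to0, \]
because $u$ is bounded and $u(x,x')+u(x',x)\to0$ in probability. So $v=0$, which proves the claim.

For $z,z'\in\R^d$, let $e(z,z')$ be the unit vector from $z$ toward~$z'$, with $e(z,z)=0$. Unless $z=z'=z''$, we have
\begin{equation}\label{triangle}
\langle e(z,z'),e(z,z'')\rangle+\langle e(z',z''),e(z',z)\rangle+\langle e(z'',z),e(z'',z')\rangle\ge1.
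\end{equation}
Indeed, the cosines of the angles of a triangle have sum at least~$1$, and the sum in \eqref{triangle} is exactly~$1$ in the degenerate cases. Take $z=R_xm$, $z'=R_xm'$, and $z''=R_xm''$. The map $R_x$ is bi-Lipschitz on a neighborhood of $m$ in~$M$. Hence $u(x',x'')-e(z',z'')\to0$ in probability, and likewise for the other five ordered pairs. We also have $\E\langle u(x,x'),u(x,x'')\rangle=\|v_j\|_2^2$. By the symmetry of the three points, \eqref{triangle} therefore gives
\[ \operatorname{Prob}(x\ne x')\le3\|v_j\|_2^2+o(1)\to0. \]

The function $x\mapsto\sigma^j_x(\{x\})$ is invariant, so it is constant, and its value is $\operatorname{Prob}(x=x')$. For large~$j$, this exceeds $1/2$. Then $\sigma^j_x$ is carried by atoms of mass greater than $1/2$, so it is a point mass. This completes Step~2. Combining the first $j$ maps, we have a single finite-rank map $f\colon X_0\to\R^N$, such that $x\mapsto(y,f(x))$ is injective on a $\sigma$-conull set.

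\smallskip
\emph{Step 3. Invariance.}
Lift $f$ to~$X$, and $c_f$ to~$Y$. There are three commuting actions on $Y\times\Orth(N)$: the group $G_q$ acts by $g(y,k)=(gy,c_f(g,y)k)$, the group $K_p$ acts on the first factor, and $\Orth(N)$ acts by right translations on the second. Since $G_q$ is ergodic on~$Y$, the compact group $\Orth(N)$ is ergodic on the space of $G_q$-ergodic components. So this space is homogeneous, say $\Orth(N)/D$. The group $K_p$ acts on it through a continuous homomorphism to the Lie group $N_{\Orth(N)}(D)/D$. As $K_p$ is profinite, the kernel $K'$ is open. Thus every bounded $G_q$-invariant function on $Y\times\Orth(N)$ is $K'$-invariant.

Let $\eta_y$ be the fiber measures of~$\eta$. For $\phi\in C_c(\R^N)$, the function
\[ (y,k)\mapsto\int\phi\bigl(k^{-1}f(y,m)\bigr)\,d\eta_y(m) \]
is $G_q$-invariant, so it is invariant under each $h\in K'$. Since $f(hy,\cdot)=f(y,\cdot)$, it follows that $\eta_{hy}$ and $\eta_y$ have the same image under $f(y,\cdot)$. Both $\eta$ and $h^{-1}\eta$ project to~$\sigma$, so both fiber measures are carried by the set on which $f(y,\cdot)$ is known to be injective. Hence $\eta_{hy}=\eta_y$.
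\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
Since $A$ is ergodic on~$Y$, almost every ergodic component of the given measure $\mu$ is in~$\cP$. So we may assume $\mu$ is ergodic. Lemma~\ref{oneprime} makes it $G_q$-invariant for some~$q$. Let $\mu=\int\eta\,d\tau(\eta)$ be its $G_q$-ergodic decomposition. Almost every $\eta$ is in~$\cP$.

Let $p\ne q$, and let $a=a_p^{\pm1}$. Since $a$ commutes with~$G_q$, it preserves~$\tau$. Let $Z_n$ be the set of $\eta$ that are $H_n(a)$-invariant. These sets increase with~$n$, and their union is conull by Lemma~\ref{HS}. They all have the same measure, because $Z_n=a^{-n}Z_0$. So each is conull, and $\mu$ is $U(a)$-invariant. Therefore $\mu$ is $G_p$-invariant.
\end{proof}

\subsection{Subexponential growth}

Fix a $\Gamma$-bundle~$E$. For $g\in G$, put
\[ f_g(y)=\ell_E(\beta(g,y)),\qquad\Phi(g)=\int_Yf_g(y)\,dy. \]
Then $\Phi$ is symmetric, subadditive, $K$-bi-invariant, and bounded on compact sets. The next lemma uses the construction of measures with a nonzero exponent from \cite{BFH}. Because $\Phi$ is an average over~$Y$, these measures automatically project to~$dy$.

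\begin{lem}\label{average}
For each $p\in S$, we have $\Phi(g)=o(|g|)$ as $g\to\infty$ in~$G_p$.
\end{lem}

\begin{proof}
The lattice of cocharacters is generated by finitely many regular ones. By the Cartan decomposition and subadditivity, it therefore suffices to show that $\theta=\lim\Phi(a^n)/n$ is zero for each regular $a\in G_p$. Suppose $\theta>0$, and choose $A$ with $a_p=a$.

Let $E^1$ be the unit sphere bundle of~$E$. The group $G$ acts on $Y\times E^1$, with the additive cocycle $\psi(g,(y,\xi))=\log\|\beta(g,y)\xi\|$. Let $\widehat\cP$ be the set of probability measures on $Y\times E^1$ that project to~$dy$, with the topology given by integration against $L^1(Y;C(E^1))$. This is a compact convex set, on which each element of $G$ acts continuously. By \eqref{integrable}, the function $J(\nu)=\int\psi(a,\cdot)\,d\nu$ is continuous on~$\widehat\cP$.

For a suitable choice of sign, and infinitely many~$n$, there is a measurable map $\xi_n\colon Y\to E^1$ with $\pm\int\psi(a^n,(y,\xi_n(y)))\,dy\ge n\theta/2$. Average the measure on the graph of $\xi_n$ over $e,a,\dots,a^{n-1}$, and pass to a limit. This gives an $a$-invariant $\nu\in\widehat\cP$ with $\pm J(\nu)\ge\theta/2$. The set of all such $\nu$ is compact and convex. It is also $A$-invariant, because
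\[ \psi(a,bz)-\psi(a,z)=\psi(b,az)-\psi(b,z)\quad\text{for }b\in A. \]
By the Markov--Kakutani Theorem, we may take $\nu$ to be $A$-invariant.

The projection of $\nu$ to~$X$ is $G_p$-invariant, by Proposition~\ref{rigidity}. Applying Theorem~\ref{CSR} to its ergodic components shows that $\psi(a^n,\cdot)/n\to0$ in $\nu$-measure. But the Birkhoff Ergodic Theorem says that this sequence converges in $L^1(\nu)$ to a function with integral $J(\nu)\ne0$.
\end{proof}

From now on, $p$ and $q$ are two fixed, distinct primes in~$S$, and $\lambda=\lambda_q$. To turn the average estimate into a pointwise one, we use equidistribution of the random walk on~$G_q$.

\begin{lem}\label{equi}
There are a constant $C_0$, and a function $g\mapsto C_g$ that is bounded on compact subsets of~$G_S$, such that
\[ \int f_g(hy)\,d\lambda^{*n}(h)\le\Phi(g)+C_0+C_g\,2^{-n}e^{C_0\delta(y)} \]
for all $g\in G_S$, all $y\in Y$, and all $n\ge0$.
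\end{lem}

\begin{proof}
The case $n=0$ follows from \eqref{integrable}, so let $n\ge1$. Put $W=Q_\infty\times(K\cap g^{-1}Kg)$, and let $dw$ be normalized Haar measure on this set. For $w\in W$, both $w$ and $w'=gwg^{-1}$ are in~$Q$, and
\[ \beta(w',gz)\,\beta(g,z)=\beta(g,wz)\,\beta(w,z)\quad\text{for all }z\in Y. \]
So \eqref{integrable} gives $f_g(z)\le F(wz)$, where
\[ F(z)=f_g(z)+C\delta(z)+C\delta(gz), \]
and $C$ is independent of~$g$. Since $\lambda$ is $K_q$-bi-invariant, it commutes with $dw$ under convolution. Therefore
\[ \int f_g(hy)\,d\lambda^{*n}(h)\le\iint F(hwy)\,d\lambda^{*n}(h)\,dw. \]
The law of $wy$ has density at most $\#(\Gamma\cap Q^{2\delta(y)+2})/\operatorname{vol}(W)$ with respect to the invariant measure on~$Y$. By Lemma~\ref{facts}(\ref{facts-LMR}), the numerator is $e^{O(\delta(y))}$. So Lemma~\ref{facts}(\ref{facts-T}) bounds the double integral by
\[ \int_YF+2^{-n}\,\|F\|_2\,e^{O(\delta(y))}/\operatorname{vol}(W). \]
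Finally, $\int F=\Phi(g)+2C\int\delta$, and $\|F\|_2/\operatorname{vol}(W)$ is bounded when $g$ stays in a compact set.
\end{proof}

Let $\Delta$ be the group of all $\gamma\in\Gamma$ whose components at the primes of $S\smallsetminus\{p\}$ lie in~$K$. It is commensurable with $\GG(\Z[1/p])$. We regard it as a lattice in $G_\infty\times G_p$, and write $\gamma=(\gamma_\infty,\gamma_p)$. Its projection to $G_\infty$ is dense, by Lemma~\ref{facts}(\ref{facts-dense}).

\begin{prop}\label{growth}
For every compact $B\subset G_\infty$ and every $\epsilon>0$, there is a constant~$C$, such that
\[ \ell_E(\gamma)\le\epsilon|\gamma_p|+C\quad\text{for all }\gamma\in\Delta\text{ with }\gamma_\infty\in B. \]
\end{prop}

\begin{proof}
Let $g=\gamma_p$ and $y=e\Gamma$. In~$G$, we have $\gamma=cg$, where $c$ lies in the compact set $B\times K$ and commutes with~$g$. So $gy=c^{-1}\Gamma$, and there is a bound $R=R(B)$ for both $\delta(y)$ and $\delta(gy)$. Furthermore,
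\[ \beta(g,y)=\bigl(\omega(gy)^{-1}c^{-1}\bigr)\,\gamma\,\omega(y), \]
and the two outer factors lie in a finite subset of~$\Gamma$. So it suffices to bound $f_g(y)$.

Every $h\in G_q$ commutes with~$g$. The cocycle identity therefore gives
\begin{equation}\label{detour}
f_g(y)\le f_h(y)+f_g(hy)+f_h(gy).
\end{equation}
We will choose $h$ at random. Suppose $\lambda$ is supported in~$Q^r$. By Lemma~\ref{average}, there is an integer $k\ge1$, such that $\Phi(g')+C_0\le\epsilon k$ for all $g'\in(G_p\cup G_q)\cap Q^{rk}$. Let $C_1$ bound $C_{g'}$ on this set. Let $n$ be the least multiple of~$k$ with $n\ge2(C_0+1)|g|$, and let $h$ have law $\lambda^{*n}$.

Write $h$ as a product of $n/k$ independent elements with law $\lambda^{*k}$. For $z=y$ and for $z=gy$, subadditivity and Lemma~\ref{equi} yield
\[ \E f_h(z)\le\sum_{i<n/k}\bigl(\epsilon k+C_12^{-ik}e^{C_0R}\bigr)\le\epsilon n+2C_1e^{C_0R}. \]
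Next, cut a shortest word for~$g$ into pieces, to write $g=g_N\cdots g_1$ with $g_i\in G_p\cap Q^k$ and $N=\lceil|g|/k\rceil$. The points $y_i=g_i\cdots g_1y$ satisfy $\delta(y_i)\le R+|g|$. So Lemma~\ref{equi} yields
\[ \E f_g(hy)\le\sum_{i=1}^N\E f_{g_i}(hy_{i-1})\le N\bigl(\epsilon k+C_12^{-n}e^{C_0(R+|g|)}\bigr)\le\epsilon(|g|+k)+C_1e^{C_0R}. \]
Taking expectations in \eqref{detour}, we find $f_g(y)\le(4C_0+5)\epsilon|g|+C$. This is sufficient, because $C_0$ does not depend on~$\epsilon$.
\end{proof}

\subsection{An equivariant family of metrics}

As in \cite{BFH}, we now apply the strong property~$(T)$ of Lafforgue \cite{Laf} and Liao \cite{Liao}. We need de la Salle's version. A \emph{two-step representation} of $G_p$ consists of Banach spaces $V_0,V_1,V_2$ and strongly continuous maps $\pi_i\colon G_p\to B(V_i,V_{i+1})$, for $i=0,1$, such that $\pi_1(g)\pi_0(g')$ depends only on~$gg'$. This product is denoted by $\pi(gg')$.

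\begin{thm}[{\cite[Thm.~1.3]{dlS}}]\label{strongT}
There exist $s_0,t_0>0$, and probability measures $\nu_n$ on $\{g\in G_p : |g|\le n\}$, with the following property. If $V_1$ is a Hilbert space, and $\|\pi_i(g)\|=O(e^{s_0|g|})$ for $i=0,1$, then there is an operator $T\colon V_0\to V_2$, such that
\[ \|\pi(\nu_n)-T\|=O(e^{-t_0n}),\quad\text{and}\quad\pi(\delta_g*\nu_n)\to T\ \text{ in norm, for every }g\in G_p. \]
\end{thm}

\begin{prop}\label{metrics}
There is a family $\{\mg_{[t]}\}_{t\in G_\infty}$ of Riemannian metrics on~$M$, jointly $C^\infty$ on $G_\infty\times M$, such that $\mg_{[t\gamma_\infty^{-1}]}=\gamma_*\mg_{[t]}$ for all $\gamma\in\Delta$.
\end{prop}

\begin{proof}
Fix $k>d$, and let $\cH$ be the Sobolev space $W^{k,2}$ of symmetric $2$-tensors on~$M$. Put $B=Q_\infty$. Apply Proposition~\ref{growth} to the sum of $TM$ and the bundle of $k$-jets of symmetric $2$-tensors. (The first summand controls the Jacobian.) For every $\epsilon>0$, we obtain
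\begin{equation}\label{sobolev}
\|\gamma\|_{\cH\to\cH}\le C_\epsilon e^{\epsilon|\gamma_p|}\quad\text{and}\quad\gamma_*\mg_0\ge C_\epsilon^{-1}e^{-\epsilon|\gamma_p|}\mg_0,\qquad\text{if }\gamma\in\Delta,\ \gamma_\infty\in B^2.
\end{equation}

Let $Y'=(G_\infty\times G_p)/\Delta$. Since $\Delta$ is dense in~$G_\infty$, every point of $Y'$ has a representative in $B\times G_p$. Choose a $K_p$-equivariant Borel section $s\colon Y'\to B\times G_p$ that minimizes $|s(y)_p|$. Let $\Omega$ be the image of $B\times Q_p$ in~$Y'$. For $g\in G_p$, the element $\gamma(g,y)=s(gy)^{-1}g\,s(y)$ of $\Delta$ has its real component in~$B^2$. By minimality,
\begin{equation}\label{return}
|\gamma(g,y)_p|\le2|g|+2\quad\text{whenever }y\in\Omega\text{ or }gy\in\Omega.
\end{equation}

The group $G_p$ acts by left translation on the measurable maps $F\colon G_\infty\times G_p\to\cH$ that satisfy $F(z\gamma)=\gamma^{-1}_*F(z)$ for $\gamma\in\Delta$. Explicitly,
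\[ (gF)(s(gy))=\gamma(g,y)_*F(s(y)). \]
Let $V_1$ be the Hilbert space of such maps with $F\circ s\in L^2(Y';\cH)$, and let $V_0=V_2$ be the subspace of those supported over~$\Omega$. Put $\pi_0(g)F=gF$ and $\pi_1(g)F=1_\Omega\cdot gF$. By \eqref{sobolev} and \eqref{return}, these operators have norm $O(e^{\epsilon|g|})$ for every $\epsilon>0$. They are strongly continuous in~$g$, because the open subgroup $K_p$ acts on each $V_i$ by a continuous unitary representation. So Theorem~\ref{strongT} applies (after complexification).

Define $F_0\in V_0$ by $F_0\circ s=1_\Omega\,\mg_0$, and let $F_n=\int gF_0\,d\nu_n(g)$. Only finitely many elements of $\Delta$ are needed to carry the points of $B\times K_p$ into $s(\Omega)$, so restriction is a bounded map $V_2\to L^2(B\times K_p;\cH)$. Hence, for every $g\in G_p$, the maps $gF_n$ converge in $L^2(B\times K_p;\cH)$, to a limit that is independent of~$g$. Taking $g\in K_p$ shows that the limit depends only on the coordinate in~$B$. The translates of the interior of $B$ by $\Delta$ cover~$G_\infty$. By equivariance, $F_n$ therefore converges locally in~$L^2$ on all of $G_\infty\times G_p$, to a map $(t,g)\mapsto\mh(t)$ that satisfies $\mh(t\gamma_\infty^{-1})=\gamma_*\mh(t)$. The maps $F_n$ do not depend on~$k$, so neither does~$\mh$.

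Choose a nonnegative $\phi\in C^\infty(G_\infty)$ with integral~$1$ and support in~$B$, and put
\[ \mg_{[t]}=\int_{G_\infty}\phi(z)\,\mh(zt)\,dz. \]
This family is equivariant. It is smooth in~$t$, with values in every Sobolev space, so it is jointly~$C^\infty$.

It remains to prove positivity. Put $\mh_n=\int_{B\times K_p}\phi(z)F_n(z,g)\,dz\,dg$. By the Sobolev Embedding Theorem, $\|\mh_n-\mg_{[e]}\|_{C^0}=O(e^{-t_0n})$. By \eqref{sobolev} and \eqref{return}, for every $\epsilon>0$ there is some $c>0$, such that
\[ F_n(z,g)\ge c\,e^{-\epsilon n}\,w_n\bigl((z,g)\Delta\bigr)\,\mg_0\ \text{ on }B\times K_p,\qquad\text{where }w_n=\int1_{g'\Omega}\,d\nu_n(g'). \]
Apply Theorem~\ref{strongT} to the unitary representation on $L^2(Y')$. Since $G_p$ is ergodic on~$Y'$, we see that $w_n$ converges in $L^2$ to the measure of~$\Omega$, which is a positive constant. So $\mh_n\ge c'e^{-\epsilon n}\mg_0$ for large~$n$, with $c'>0$. Choosing $\epsilon<t_0$, we conclude that $\mg_{[e]}$ is positive definite. The same is then true for $t$ near~$e$, and hence, by equivariance and the density of~$\Delta$, for all~$t$.
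\end{proof}

\subsection{Extending the action}

For $\gamma\in\Lambda$, let $\bar\gamma\in G_\infty\times\Homeo(M)$ be the pair consisting of $\gamma_\infty$ and the diffeomorphism by which $\gamma$ acts. Let $L'$ be the closure of $\{\bar\gamma : \gamma\in\Delta\}$, and let $L$ be its identity component.

The group $L'$ acts on $G_\infty\times M$ by $(g,f)(t,m)=(tg^{-1},f(m))$. It preserves the sum of a right-invariant metric on $G_\infty$ and the fiberwise metric of Proposition~\ref{metrics}, and it is closed in the isometry group. By the Myers--Steenrod Theorem, $L'$ is a Lie group, and its action on $M$ is~$C^\infty$. The elements that lie over a compact subset of $G_\infty$ are uniformly bi-Lipschitz on~$M$, so the projection $L'\to G_\infty$ is proper. Its image is dense, so it is onto. Hence $L$ has finite index in~$L'$, and $L\to G_\infty$ is a surjection with a compact kernel~$N$.

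Replace $\Delta$ with the finite-index subgroup that maps into~$L$. Then $\Delta$ is dense in~$L$, and so is each of its subgroups of finite index. We use two theorems of Margulis.

\begin{thm}[{\cite[Ch.~VIII, Thms.~(A) and (B)(iii)]{Mar}}]\label{margulis}
\leavevmode
\begin{enumerate}
\item\label{margulis-NST} Every noncentral normal subgroup of~$\Lambda$ has finite index.
\item\label{margulis-SR} Every finite-dimensional real representation of~$\Delta$ agrees, on a subgroup of finite index, with a continuous representation of~$G_\infty$.
\end{enumerate}
\end{thm}

\begin{lem}
$N$ is finite.
\end{lem}

\begin{proof}
By Theorem~\ref{margulis}(\ref{margulis-SR}) and density, the adjoint representation of $L$ factors through~$G_\infty$. So $N$ is central. Let $\widetilde G$ be the universal cover of the Lie group~$G_\infty$. The Levi decomposition gives a homomorphism $\iota\colon\widetilde G\to L$ that lifts the covering map. Let $\widetilde\Delta$ be the inverse image of $\Delta$ in~$\widetilde G$. It is finitely generated, and it is a lattice in $\widetilde G\times G_p$, with a quotient $Y'$ on which $G_p$ is ergodic.

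We claim that every homomorphism $\tau\colon\widetilde\Delta\to\Z$ is trivial. Composing $\tau$ with a return cocycle gives a cocycle $G_p\times Y'\to\Z$. Over an ergodic, probability-preserving action of a Kazhdan group, every $\Z$-valued cocycle is a coboundary \cite[Thm.~9.1.1]{Zbook}. So there is a measurable function $f\colon\widetilde G\times G_p\to\Z$, with
\[ f(gz\gamma)=f(z)+\tau(\gamma)\quad\text{for }g\in G_p\text{ and }\gamma\in\widetilde\Delta. \]
For $t\in\widetilde G$, the difference $f(tz)-f(z)$ is a $G_p$-invariant function on~$Y'$, so it is constant. These constants define a measurable homomorphism $\widetilde G\to\Z$, which must be trivial. Thus $f$ is constant, and $\tau=0$.

So $\widetilde\Delta$ has finite abelianization. For $\tilde\gamma\in\widetilde\Delta$ lying over $\gamma\in\Delta$, put $\zeta(\tilde\gamma)=\iota(\tilde\gamma)^{-1}\bar\gamma$. This defines a homomorphism to the abelian group~$N$, so it has finite image. It follows that $\iota(\widetilde G)$ is a finite cover of~$G_\infty$, and hence is closed in~$L$. It also follows that $\iota(\widetilde G)$ contains a finite-index subgroup of~$\Delta$. Therefore $\iota(\widetilde G)=L$.
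\end{proof}

Thus $L$ is a connected, finite cover of~$G_\infty$. Since $\Lambda$ commensurates~$\Delta$, and $L$ is the closure of each finite-index subgroup of~$\Delta$, the elements $\bar\gamma$ normalize~$L$ for all $\gamma\in\Lambda$. So
\[ \Lambda_0=\{\gamma\in\Lambda : \bar\gamma\in L\} \]
is a normal subgroup of~$\Lambda$. It contains~$\Delta$, so Theorem~\ref{margulis}(\ref{margulis-NST}) shows that it has finite index. The map $\gamma\mapsto\bar\gamma$ is the desired lift of~$\Lambda_0$, and Theorem~\ref{main} is proved.

\section{Proofs of Corollary~\ref{dims} and Theorem~\ref{SLn}}

To handle groups that are not simply connected, we follow the last step of \cite{MZ}. It rests on two facts from \cite[\S2]{MZ}, the second of which comes from a theorem of Mann and Su \cite{MS}.
\begin{itemize}
\item If $\GG$ is connected, with simply connected cover $\pi\colon\widetilde\GG\to\GG$, then $\pi(\widetilde\GG(\Q))$ is normal in $\GG(\Q)$, and the quotient is abelian of finite exponent. (The proof does not require $\GG$ to be isotropic.)
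\item Every abelian group of homeomorphisms of a compact manifold that has finite exponent is finite.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{dims}]
All three conclusions pass from a finite-index subgroup to the whole group, so we may assume $\GG$ is connected. Let $\Sigma$ be the acting group. Apply Theorem~\ref{main} to $\Lambda=\widetilde\GG(\Q)\cap\pi^{-1}(\Sigma)$, and let $L_M$ be the image of $L$ in $\Homeo(M)$. It is a connected, semisimple Lie group with finite center, and its simple ideals are among the~$\mathfrak h$.

We claim that a finite-index subgroup of $\Sigma$ acts through~$L_M$. The group $L$ is the identity component of the closure of $\{\bar\gamma : \gamma\in\Lambda\}$. Since $\Sigma$ acts by conjugation on~$\widetilde\GG$ and preserves~$\Lambda$, it normalizes~$L_M$. Let $D$ be the group generated by $L_M$ and the image of~$\Sigma$, and let $Z$ be the centralizer of $L_M$ in~$D$. Then $ZL_M$ has finite index in~$D$, because $L_M$ has a finite outer automorphism group. Also, $Z\cap L_M$ is finite, and $\Lambda$ has finite image in $D/L_M$. By the first fact, $Z$ has a finite normal subgroup whose quotient is abelian of finite exponent. So $Z$ is virtually nilpotent, of finite exponent. Every infinite nilpotent group has an infinite abelian subgroup, so the second fact shows that $Z$ is finite. This proves the claim.

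If $\GG(\R)$ is compact, then so is~$L_M$, and averaging a metric proves (\ref{dims-cpt}).

If the action is not finite, then $L_M$ has a nontrivial, connected, simple normal subgroup~$H$, whose Lie algebra we may identify with some~$\mathfrak h$. A nontrivial $H$-orbit has dimension at least $c(\mathfrak h)$. This proves (\ref{dims-gen}), and also (\ref{dims-vol}) if $H$ is compact.

Suppose, finally, that $H$ is noncompact and that $\Sigma$ preserves a volume. Since $\Lambda_0$ is dense in~$L$, the volume is $H$-invariant. Assigning to each point of $M$ the Lie algebra of its stabilizer yields an $H$-invariant finite measure on the union of the Grassmannians of~$\mathfrak h$. By the Borel Density Theorem, in Furstenberg's form \cite[\S3.2]{Zbook}, this measure is carried by the ideals $0$ and~$\mathfrak h$. The points that are not fixed by $H$ form a nonempty open set, so one of them has a discrete stabilizer. Hence $\dim M\ge\dim\mathfrak h$.
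\end{proof}

\begin{proof}[Proof of Theorem~\ref{SLn}]
The group $\SL(n,\Q)$ has no proper subgroup of finite index, so Theorem~\ref{main} holds with $\Lambda_0=\SL(n,\Q)$. The group $L$ is either $\SL(n,\R)$ or its double cover. In the double cover, lifts of the commuting matrices
\[ \operatorname{diag}(-1,-1,1,1,\dots,1)\quad\text{and}\quad\operatorname{diag}(-1,1,-1,1,\dots,1) \]
do not commute, since they are $\pm e_1e_2$ and $\pm e_1e_3$ in $\operatorname{Spin}(n)$. So $\SL(n,\Q)$ does not lift to the double cover, and $L=\SL(n,\R)$. Uniqueness follows from density, and the dimension bound follows from Corollary~\ref{dims}(\ref{dims-vol}).
\end{proof}

\begin{rem}
The exclusion of type~$A_1$ ensures that the simple factors of $G_p$ have rank at least two. We needed this for property~$(T)$, for Theorem~\ref{CSR}, and for Theorem~\ref{strongT}, so we obtain no result for $\SL(2,\Q)$. The assumption that there are more than $d$ split primes was used only in Lemma~\ref{oneprime}; the rest of the proof needs just two. We do not know whether the conclusion of Theorem~\ref{main} holds for $\SL(n,\Z[1/p])$ in every dimension.
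\end{rem}

\end{document}
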